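# Sobolev regularity of ∞-harmonic functions in three dimensions, and estimates for the p-Laplacian independent of p

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every ∞-harmonic function in three dimensions satisfies $|\nabla u|^s\in W^{1,2}_{\rm loc}$ for all $s>1/2$, and that its equation holds almost everywhere in the form $\nabla|\nabla u|\cdot\nabla u=0$. Such results were known only in the plane. The estimate holds for $p$-harmonic functions with a constant independent of $p\in(2,\infty]$. It yields bounds in $W^{t,6}_{\rm loc}$ for every $t<4/3$, also independent of $p$.

## 1. Introduction

A function is $p$-harmonic if it is a weak solution of $\operatorname{div}(|\nabla u|^{p-2}\nabla u)=0$. It is ∞-harmonic if it is a viscosity solution of $\Delta_\infty u:=D^2u\,\nabla u\cdot\nabla u=0$.

Weimar [W] showed that the interior smoothness of solutions of the $p$-Poisson equation with bounded source can stop at $1+\frac1{p-1}$, in whichever Lebesgue norm it is measured. With a source, all smoothness beyond the first derivative is therefore lost as $p\to\infty$. We ask how much survives when there is no source. This is the problem of Sobolev regularity for ∞-harmonic functions.

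### Previous results

*The plane.* Koch, Zhang and Zhou [KZZ] proved that planar ∞-harmonic functions satisfy $|\nabla u|^s\in W^{1,2}_{\rm loc}$ for all $s>0$. Their proof rests on the sign of the planar Hessian determinant.

*Dimension $n\ge3$, $p=\infty$.* Evans and Smart [ES] proved everywhere differentiability. A recent preprint [O] proves $C^{1,\alpha}$ regularity with a non-explicit $\alpha>0$. To my knowledge, neither weak differentiability of a power of $|\nabla u|$ nor any explicit order of smoothness of $\nabla u$ was known.

*Dimension $n\ge3$, $p<\infty$.* Manfredi and Weitsman [MW] proved $W^{2,2}_{\rm loc}$ regularity for $p<3+\frac2{n-2}$. For $n=3$ and $p>2$, Dong, Peng, Zhang and Zhou [DPZZ] obtained $|\nabla u|^{s-1}\nabla u\in W^{1,2}_{\rm loc}$ for $s>(p-1)/4$. Kim [K1] enlarged these ranges slightly in every dimension. In dimension three, a manuscript of Jin, which I know through [K1, K2], uses the curvature of level surfaces to treat every finite $p>2$. Building on it, Kim [K2] reaches some $s<1/2$ for each such $p$. These are results for fixed finite $p$.

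### New results

**Theorem 1.** Let $2<p\le\infty$, and let $u$ be $p$-harmonic in an open set $\Omega\subset\mathbb R^3$. For every $s>1/2$ we have $|\nabla u|^s\in W^{1,2}_{\rm loc}(\Omega)$. Whenever $\overline B_{2r}\subset\Omega$,
$$\int_{B_r}\big|\nabla|\nabla u|^s\big|^2\,dx\le C_s\,r\,\|\nabla u\|_{L^\infty(B_{2r})}^{2s},$$
where $C_s$ depends only on $s$. Moreover:

- (a) If $p=\infty$, then $\nabla|\nabla u|\cdot\nabla u=0$ almost everywhere.
- (b) If $p<\infty$, then $\int_{B_r}|D^2u|^2\le C\,p\,r\,\|\nabla u\|^2_{L^\infty(B_{2r})}$, with $C$ absolute.

**Theorem 2.** Let $2<p\le\infty$, and let $u$ be $p$-harmonic near $\overline B_4\subset\mathbb R^3$. For $0<|h|\le10^{-3}$,
$$\|u(\cdot+h)+u(\cdot-h)-2u\|_{L^6(B_1)}\le C\,|h|^{4/3}\Big(\log\frac1{|h|}\Big)^{7/6}\|\nabla u\|_{L^\infty(B_4)},$$
with $C$ absolute. In particular $u\in W^{t,6}_{\rm loc}$ for all $t<4/3$, with bounds independent of $p$.

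Aronsson's ∞-harmonic function $|x_1|^{4/3}-|x_2|^{4/3}$ has $|\nabla u|\notin W^{1,3}_{\rm loc}$ and $D^2u\notin L^{3/2}_{\rm loc}$. So there is no $L^2$ bound for the full Hessian that is independent of $p$. Theorem 2 is an integral version, up to a logarithm, of the conjectured $C^{1,1/3}$ regularity of ∞-harmonic functions. I do not prove that conjecture, and I do not treat $n\ge4$ or $0<s\le1/2$.

### Method

The link between Hessian integrals and the Euler characteristic of level surfaces goes back to Stern [S], and underlies the work of Jin and Kim. If one localises it by cutting the surfaces with a ball, the boundary term contains the full Hessian, which is not controlled as $p\to\infty$. We localise in a different way.

1. We subtract from $u$ a function $\Psi$ obtained by revolving a planar solution of Aronsson type [A] into a solid torus. Morse theory gives an upper bound for the alternating sum of the critical values of $u-\Psi$.
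2. We average over rigid motions of $\Psi$. Up to terms linear in $D^2u$, the average is a weighted Dirichlet integral of $|\nabla u|$. The weight is nonnegative because it solves a heat equation on $S^2$.
3. Every term linear in $D^2u$ is a divergence up to an error $O(1+|\nabla|\nabla u||)$. The reason is that $S^2$ has no nonzero holomorphic quadratic differentials.

## 2. The a priori estimate

For $\varepsilon>0$ and $\tau\ge0$ put
$$a(\xi)=I+\frac{\xi\otimes\xi}{\varepsilon+\tau|\xi|^2},\qquad \mathcal Lv=a(\nabla v):D^2v,\qquad K(w)=1+\frac{w^2}{\varepsilon+\tau w^2}.$$
For $\tau=1/(p-2)$, the equation $\mathcal Lu=0$ is the usual regularised $p$-Laplace equation. For $\tau=0$ it is $\Delta_\infty u+\varepsilon\Delta u=0$. The family of equations is invariant under rigid motions and under $u\mapsto c\,u(r\,\cdot)/r$, which changes only $\varepsilon$. We have
$$K\ge1,\qquad K(0)=1,\qquad wK'\le2(K-1)\le K^2/2. \tag{2.1}$$

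For a smooth function $v$ write $w=|\nabla v|$. Where $w>0$, put $\nu=\nabla v/w$, so that $\nabla w=D^2v\,\nu$, and set
$$v_{\nu\nu}=D^2v\,\nu\cdot\nu,\qquad e[v]=|\nabla w|^2+(K(w)-1)v_{\nu\nu}^2 .$$
Integrals of such expressions are taken over $\{w>0\}$.

A symmetric $3\times3$ matrix satisfies $\operatorname{cof}M=M^2-(\operatorname{tr}M)M+(\operatorname{tr}\operatorname{cof}M)I$. Hence
$$-(I-\nu\otimes\nu):\operatorname{cof}D^2v=|\nabla w|^2-v_{\nu\nu}\Delta v=e[v]-v_{\nu\nu}\,\mathcal Lv. \tag{2.2}$$

**Proposition 3.** Let $u\in C^\infty(\overline B_2)$ satisfy $\mathcal Lu=0$ and $|\nabla u|\le1$. For every $s>1/2$,
$$\int_{B_1}w^{2s-2}e[u]\,dx\le C_s,$$
with $C_s$ independent of $\varepsilon$ and $\tau$.

Fix an integer $k\ge5$ and put
$$\delta=1/k,\qquad N=1+\delta,\qquad s=N^2-\tfrac12<1 .$$
These values of $s$ decrease to $1/2$, and $w\le1$, so it suffices to prove Proposition 3 for them. In Sections 3–7, constants depend only on $k$ unless a subscript indicates otherwise.

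## 3. The comparison function

### An ordinary differential equation

There is a solution $\ell$ on $(0,\infty)$ of
$$w\ell'=b-\ell(\ell-1),\qquad b:=K(w)(N^2-\ell),$$
such that
$$N\le\ell<N^2,\qquad 0<b\le2. \tag{3.1}$$

To see this, start at a small $w_0$ with $\ell(w_0)=N$, so that $b(w_0)\le2$. The right side of the equation is nonnegative at $\ell=N$ and negative at $\ell=N^2$. Thus $\ell$ stays in $[N,N^2]$ for $w\ge w_0$. By (2.1) and $\ell(\ell-1)<1$,
$$wb'=\frac{wK'}{K}\,b-K\big(b-\ell(\ell-1)\big)\le K(1-b/2),$$
so $b\le2$. Let $w_0\to0$ and take a locally uniform subsequential limit. The limit cannot attain the value $N^2$, since its derivative would be negative at an interior maximum.

Define $\rho$ by $w\rho'=(\ell-1)\rho$ and $\rho(1)=1/4$. Then $\rho$ increases from $0$ to $\infty$, and
$$\tfrac14w^{N^2-1}\le\rho(w)\le\tfrac14w^\delta\qquad(0<w\le1). \tag{3.2}$$

### A planar solution

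Use polar coordinates $w>0$, $\theta\in\mathbb R/2\pi k\mathbb Z$ on the $k$-fold cover of the punctured plane. The gradient of $U^*=w\rho(w)\cos N\theta$ is, in complex notation,
$$Y=\rho\,e^{i\theta}(\ell\cos N\theta-iN\sin N\theta),\qquad \rho\le|Y|\le2\rho .$$
Its Hessian in the polar frame is
$$D^2U^*=\frac\rho w\begin{pmatrix}b\cos N\theta&-N(\ell-1)\sin N\theta\\-N(\ell-1)\sin N\theta&-(b/K)\cos N\theta\end{pmatrix}. \tag{3.3}$$

The determinant is negative, so $Y$ is a local diffeomorphism. It is proper as a map into $\mathbb C\setminus\{0\}$, hence a covering. Its winding number in $\theta$ is $k-(k+1)=-1$, so it is a diffeomorphism.

The Legendre transform $U$ of $U^*$ is therefore well defined on $\mathbb C\setminus\{0\}$, with
$$U(Y)=(\ell-1)w\rho\cos N\theta,\qquad \nabla U(Y)=we^{i\theta}.$$
It extends to a $C^1$ function with $U(0)=0$ and $\nabla U(0)=0$. Inverting (3.3) shows that $a(\nabla U):D^2U=0$ away from the origin. The amplitude $(\ell-1)w\rho$ is strictly increasing, because its derivative is $b\rho$. The set $D=\{|\nabla U|\le1\}$ is a smooth closed topological disc with $B_{1/4}\subset D\subset\overline B_{1/2}$.

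### The solid torus

For $y=(y',y_3)\in\mathbb R^3$ set
$$T=\{y:(|y'|-1,y_3)\in D\}\subset B_2,\qquad \Psi(y)=U(|y'|-1,y_3).$$
Call the circle $\{|y'|=1,\ y_3=0\}$ the *core*. Off the core, only the azimuthal second derivative contributes to $\mathcal L\Psi$. Therefore
$$|\mathcal L\Psi|=|\partial_1U|/|y'|\le2|\nabla\Psi|. \tag{3.4}$$

Let $\phi$ be the azimuthal angle. Then $(w,\theta,\phi)$ are coordinates on $T$ minus the core, and
$$\nabla\Psi=w\,\mathbf n(\theta,\phi),\qquad \mathbf n=(\cos\theta\cos\phi,\ \cos\theta\sin\phi,\ \sin\theta).$$
By (3.1)–(3.3), the following bounds hold, and they persist under any number of derivatives in $(\theta,\phi)$:
$$w\,\partial_wy=O(w^\delta),\qquad\partial_\theta y=O(w^\delta),\qquad\partial_\phi y=O(1),\qquad\Psi=O(w). \tag{3.5}$$
The set $\{|\nabla\Psi|<w\}$ contains the tube of radius $\rho(w)$ around the core. Hence
$$|\{y\in T:|\nabla\Psi|<w\}|\ge c\,w^{2(N^2-1)}=c\,w^{2s-1}\qquad(0<w\le1). \tag{3.6}$$

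## 4. A Morse inequality

**Lemma 4.** There is $\sigma=\sigma(k)\in(0,1)$ with the following property. Let $v\in C^\infty(\overline B_2)$ with $|\nabla v|\le\sigma$. Suppose that the critical points $c$ of $f=v-\Psi$ in $T$ are nondegenerate and do not lie on the core. Let $n(f)$ be the number of them that are local extrema. Then
$$-\sum_c(-1)^{\operatorname{ind}c}f(c)\le k+1+n(f).$$

*Proof.* We shall see that $\sum_c(-1)^{\operatorname{ind}c}=0$. So we may assume $v(0)=0$, and then $|v|\le2\sigma$.

On $\partial T$ we have $\Psi=A\cos N\theta$, where $A=(\ell(1)-1)/4\in[\delta/4,1/8]$. In the interior of $T$ we have $|\Psi|<A$.

Choose a cutoff $0\le\eta\le1$ that equals $1$ within distance $\delta/16$ of the core and is supported within distance $\delta/8$. On its support, $|\Psi|\le\delta/8\le A/2$. At distance at least $\delta/16$ from the core, (3.2) gives $|\nabla\Psi|\ge(\delta/8)^k$.

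For small $\sigma(k)$, the function $F=\eta v-\Psi$ therefore has the same critical points as $f$, and agrees with $f$ near them. It also satisfies $|F|<3A/4$ on $\operatorname{supp}\eta$. A $C^1$-small change near the core makes $F$ smooth and preserves these properties.

Consider $\Sigma_t=\{F=t\}$ for $|t|<A$. Every such $t$ is a regular value of $F|_{\partial T}$, and $\partial\Sigma_t$ consists of $2(k+1)$ circles. So there is a gradient-like vector field tangent to $\partial T$ on $\{|F|<A\}$, and the topology of $\Sigma_t$ changes only at interior critical points. A critical point of index $i$ changes $\chi(\Sigma_t)$ by $2(-1)^i$.

For $|t|>3A/4$, the surface $\Sigma_t=\{\Psi=-t\}$ is a surface of revolution disjoint from the axis, so $\chi(\Sigma_t)=0$. It follows that $\sum_c(-1)^{\operatorname{ind}c}=0$ and that $\chi(\Sigma_t)=2\sum_{f(c)<t}(-1)^{\operatorname{ind}c}$ for regular $t$. Integrating,
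$$-\sum_c(-1)^{\operatorname{ind}c}f(c)=\frac12\int_{-A}^A\chi(\Sigma_t)\,dt. \tag{4.1}$$

Let $t$ be regular. A closed component of $\Sigma_t$ bounds a compact region of $\mathbb R^3$. This region lies in the interior of $T$, because $\mathbb R^3\setminus\operatorname{int}T$ is connected. The component of $T\setminus\Sigma_t$ adjacent to the surface from the inside has $F=t$ on its boundary, so it contains a local extremum of $F$. Different closed components give different regions. Hence there are at most $n(f)$ closed components.

Closed components have $\chi\le2$, and components with boundary have $\chi\le1$. Thus $\chi(\Sigma_t)\le2n(f)+2(k+1)$, and (4.1) proves the lemma. ∎

## 5. Averaging over rigid motions

### Forms on phase space

Let
$$X=\{(x,\xi)\in\mathbb R^3\times\mathbb R^3:0<|\xi|<1\},\qquad Q=[-6,6]^3\subset B_{11}.$$
On $X$ write $\xi=w\nu$ with $\nu\in S^2$, and put $\lambda=\sum\xi_i\,dx_i$ and $\omega=d\lambda$. We write $d^3x$ and $d^3\xi$ for the volume forms. The part of a form $\Lambda$ with $i$ differentials in $x$ and $j$ in $\xi$ is denoted by $\Lambda^{i,j}$, and $d=d_x+d_\xi$.

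Every smooth form on $X$ can be written as
$$\Lambda=\Lambda'(w)+\frac{dw}w\wedge\Lambda''(w),$$
where $\Lambda'(w)$ and $\Lambda''(w)$ are forms on $\mathbb R^3\times S^2$. We say that $\Lambda\in\mathcal S^q$ if it vanishes for $x\notin Q$ and
$$\|\Lambda'(w)\|_{C^j}+\|\Lambda''(w)\|_{C^j}\le C_jw^q\qquad\text{for all }j,$$
with constants independent of $\varepsilon$ and $\tau$. No bound on derivatives in $w$ is required. Orders add under wedge products, $d_x$ preserves $\mathcal S^q$, and multiplication by $\lambda$ or $\omega$ raises the order by one.

### The averaged forms

Fix $\varphi\in C_c^\infty(B_4)$ with $0\le\varphi\le1$ and $\varphi=1$ on $B_3$. Let $dO$ be the normalised Haar volume form on $SO(3)$. Let $T^\circ$ be the interior of $T$ with the core removed. On $\mathbb R^3\times T^\circ\times SO(3)$ define
$$z=x-Oy,\qquad H=O\,D^2\Psi(y)\,O^{\mathsf T},\qquad \pi(x,y,O)=(x,O\nabla\Psi(y))\in X .$$
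In the coordinates of Section 3, $\pi$ is the identity in $(x,w)$ times the fixed bundle map $(\theta,\phi,O)\mapsto O\mathbf n(\theta,\phi)\in S^2$. Its fibres are closed 3-manifolds.

Let $\pi_*$ denote integration over the fibres. It commutes with $d$ and satisfies $\pi_*(\pi^*\alpha\wedge\gamma)=\alpha\wedge\pi_*\gamma$ [BT, §6]. Orient the fibres so that the formula
$$\pi_*\big(F\,\varphi(z)\,d^3x\wedge d^3y\wedge dO\big)=\Big(\int F\,d\mu_{x,\xi}\Big)\,d^3x\wedge d^3\xi$$
defines nonnegative measures $\mu_{x,\xi}$ on them. Let $m(x,\xi)\ge0$ be the mass of $\mu_{x,\xi}$. Thus $m(x,\cdot)$ is the density of the image of $\varphi(x-Oy)\,dy\,dO$ under $(y,O)\mapsto O\nabla\Psi(y)$.

Define
$$\Upsilon=\varphi(z)\,d^3z\wedge dO,\qquad \Xi=\pi_*\Upsilon,\qquad \Pi=\pi_*(\Psi(y)\Upsilon).$$
The form $\Upsilon$ is closed, being the pull-back of a top-degree form on $\mathbb R^3\times SO(3)$. Modulo differentials of $z$ and $O$ we have $O\,dy=dx$, hence $d\Psi=\pi^*\lambda$ and $d\xi=H\,dx$. The first of these relations gives
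$$d\Xi=0,\qquad d\Pi=\lambda\wedge\Xi. \tag{5.1}$$
The second gives, for any symmetric matrix $M$,
$$\bigwedge_{i=1}^3(d\xi-M\,dx)_i\wedge d^3z\wedge dO=\det(M-H)\,d^3x\wedge d^3y\wedge dO. \tag{5.2}$$
Since $d^3\xi\wedge d^3x=-d^3x\wedge d^3\xi$, the restriction of $\Xi$ to the plane $d\xi=M\,dx$ is
$$-\Big(\int\det(M-H)\,d\mu_{x,\xi}\Big)d^3x .$$
The same formula holds for $\Pi$, with an extra factor $\Psi$ under the integral. Comparing cubic terms in $M$, we get
$$\Xi^{0,3}=-m\,d^3\xi. \tag{5.3}$$

Now write
$$\Upsilon=\varphi(x-Oy)\bigwedge_i(dx-O\,dy)_i\wedge dO,\qquad dy=w\partial_wy\,\frac{dw}w+\partial_\theta y\,d\theta+\partial_\phi y\,d\phi .$$
A term with at most one $dx$ contains at least two factors $dy$. It therefore contains a factor $w\partial_wy$ or $\partial_\theta y$. By (3.5),
$$\Xi\in\mathcal S^0,\qquad \Pi\in\mathcal S^1,\qquad \Xi^{1,2},\ \Xi^{0,3},\ w^3m\in\mathcal S^\delta. \tag{5.4}$$

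### The averaged inequality

Call $v\in C^\infty(\overline B_{11})$ *admissible* if $v(0)=0$, $|\nabla v|\le\sigma$, and all critical points of $v$ are nondegenerate. For such $v$, let
$$\Gamma=\{(x,\nabla v(x)):x\in B_{11},\ \nabla v(x)\neq0\}\subset X,$$
oriented by $d^3x$. On $\Gamma$ we have $\lambda=dv$ and $\omega=0$. Near each of the finitely many critical points of $v$, the function $w=|\nabla v|$ is comparable to the distance from that point.

**Lemma 5.** For admissible $v$,
$$J:=\int_\Gamma(v\,\Xi-\Pi)\le C+C\int_Qw^{\delta-3}|\mathcal Lv|^3\,dx .$$

*Proof.* For $g=(z,O)$ with $|z|<4$, put $f_g(y)=v(z+Oy)-\Psi(y)$. Consider the map $(x,y,O)\mapsto(z,O)$ on the 6-manifold $\pi^{-1}(\Gamma)$. The preimages of $g$ correspond to the critical points of $f_g$ off the core. By (5.2), the map is a local diffeomorphism exactly at the nondegenerate ones.

A critical point of $f_g$ on the core occurs only if the moved core passes through a critical point of $v$. This happens for a null set of $g$. By Sard's theorem, Lemma 4 therefore applies to $f_g$ for almost every $g$.

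By (5.2), the form $\Upsilon$ on $\pi^{-1}(\Gamma)$ is the signed measure $-\det(D^2v-H)\,d\mu_{x,\nabla v(x)}\,dx$. This measure is finite. Indeed, the bounds leading to (5.4) hold before integration over the fibres, and they give $\int|\det(D^2v-H)|\,d\mu\le C_vw^{\delta-3}$.

The area formula and Lemma 4 now yield
$$J=\int\varphi(z)\Big(-\sum_c(-1)^{\operatorname{ind}c}f_g(c)\Big)dz\,dO\le C+\int\varphi(z)\,n(f_g)\,dz\,dO .$$
At a local extremum of $f_g$, the matrix $D^2v-H$ is definite and $\nabla v=O\nabla\Psi$. Since $a\ge I$, (3.4) gives
$$|\det(D^2v-H)|\le|a(\nabla v):(D^2v-H)|^3\le(|\mathcal Lv|+2w)^3 .$$
By the area formula again,
$$\int\varphi(z)\,n(f_g)\,dz\,dO\le\int_Qm(x,\nabla v)\,(|\mathcal Lv|+2w)^3\,dx .$$
Finally, $m\le Cw^{\delta-3}$ by (5.4). ∎

## 6. The average is an energy

### Terms linear in the Hessian

**Lemma 6.** Let $Z(x,\xi)$ be a symmetric matrix such that the entries of $Z$ and $w\partial_wZ$ lie in $\mathcal S^0$. For admissible $v$,
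$$\Big|\int Z(x,\nabla v):D^2v\,dx\Big|\le C\int_Q(1+|\nabla w|)\,dx .$$

*Proof.* On $S^2$, consider the operator that sends a tangent field $V$ to the trace-free symmetric part of its covariant derivative. It is an elliptic operator between bundles of rank two. Its cokernel consists of the trace-free, divergence-free symmetric tensors. These are the real parts of holomorphic quadratic differentials, and on $S^2$ they all vanish. So the operator has a linear right inverse that is continuous on $C^\infty$.

For each $(x,w)$, apply this inverse to the trace-free part of $Z(x,w\nu)|_{\nu^\perp}$. We obtain a tangent field $V$ and, by adjusting the trace, a scalar $\psi$ such that
$$\nabla_tV\cdot t+\psi|t|^2=Z\,t\cdot t\qquad\text{for all }t\perp\nu .$$
Both $V,\psi$ and their images under $w\partial_w$ lie in $\mathcal S^0$.

Put $\Theta(x,\xi)=w(V+\psi\nu)$. Its first derivatives are bounded, and $D_\xi\Theta\,t\cdot t=Z\,t\cdot t$ for $t\perp\nu$. Thus the symmetric part of $Z-D_\xi\Theta$ vanishes on $\nu^\perp\times\nu^\perp$. Consequently
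$$\big|Z:D^2v-\operatorname{div}\big(\Theta(x,\nabla v)\big)\big|\le C(1+|D^2v\,\nu|)=C(1+|\nabla w|).$$
The field $\Theta(x,\nabla v(x))$ is Lipschitz and supported in $Q$, so its divergence integrates to zero. ∎

### The weight

Put $F=w^3m$, and let $\Delta_S$ be the Laplacian in $\nu\in S^2$. Define
$$\Phi(x,w,\cdot)=\int_0^\infty e^{t\Delta_S}\big[F(x,e^{-2t}w,\cdot)\big]\,dt,\qquad \beta=\Phi/w .$$
By (5.4), $\Phi\in\mathcal S^\delta$. The heat semigroup preserves positivity, so $\Phi\ge0$. Differentiating the integrand in $t$ shows that
$$2w\,\partial_w\Phi-\Delta_S\Phi=w^3m. \tag{6.1}$$

If $x\in B_1$, then $\varphi(x-Oy)=1$ for all $y$ and $O$. Hence $m(x,\cdot)$ is radial, and
$$\Phi=\frac1{8\pi}\int_{|\xi|<w}m\,d\xi=\frac1{8\pi}\,|\{y\in T:|\nabla\Psi|<w\}| .$$
Together with (3.6), this gives
$$0\le\beta\le Cw^{\delta-1}\ \text{ everywhere},\qquad \beta\ge c\,w^{2s-2}\ \text{ for }x\in B_1. \tag{6.2}$$

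**Lemma 7.** For admissible $v$,
$$\Big|J-\int\beta(x,\nabla v)\big(e[v]-v_{\nu\nu}\mathcal Lv\big)\,dx\Big|\le C\int_Q(1+|\nabla w|)\,dx .$$

*Proof.* We use two elementary tools.

First, for $\Lambda\in\mathcal S^q$ with $q>0$, define the radial homotopy operator
$$\mathcal I\Lambda=\int_0^w\Lambda''(t)\,\frac{dt}t .$$
It lowers the number of $\xi$-differentials by one. Both $\mathcal I\Lambda$ and $w\partial_w\mathcal I\Lambda=\Lambda''$ belong to $\mathcal S^q$. If also $d\Lambda\in\mathcal S^q$, then
$$\Lambda=d\,\mathcal I\Lambda+\mathcal I\,d\Lambda. \tag{6.3}$$
This is the usual homotopy formula for the dilations $\xi\mapsto t\xi$; the term at $t=0$ vanishes because $q>0$. For fixed $x$, the same formula holds with $d_\xi$ in place of $d$.

Second, let $\alpha\in\mathcal S^0$ be a 2-form with $\alpha^{0,2}\in\mathcal S^\delta$. Its pull-back to a sphere of radius $r$ around a critical point of $v$ has total mass $O_v(r^\delta)$. Hence Stokes' theorem on $\Gamma$ has no boundary terms for $\alpha$ or for $v\alpha$.

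*Step 1: removing the factor $v$.* Apply the Poincaré lemma with compact supports in the $x$-variables [BT, §4] to the closed form $\Xi$. Its homotopy operator consists of integrations in $x_1,x_2,x_3$ and multiplications by fixed smooth functions of $x$. It preserves each $\mathcal S^q$ and lowers the number of $dx$'s by one. By (5.4), we obtain
$$\Xi=d\alpha+\varphi_0\,d^3x,\qquad \alpha,\varphi_0\in\mathcal S^0,\qquad\alpha^{0,2}\in\mathcal S^\delta .$$
Put $\Lambda=-\lambda\wedge\alpha-\Pi\in\mathcal S^1$. Stokes' theorem gives
$$J=\int_\Gamma\Lambda+O(1). \tag{6.4}$$
Since $\lambda\wedge d^3x=0$, equations (5.1) and (5.3) give
$$d\Lambda=-\omega\wedge\alpha,\qquad d_\xi\alpha^{0,2}=-m\,d^3\xi. \tag{6.5}$$

*Step 2: the energy form.* Let $*d\xi_1=d\xi_2\wedge d\xi_3$, and cyclically. Set
$$B=-\beta\,(I-\nu\otimes\nu),\qquad\Lambda_0=\sum_{i,j}B_{ij}\,dx_i\wedge*d\xi_j\in\mathcal S^1 .$$
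By (2.2), on $\Gamma$ we have
$$\Lambda_0=(B:\operatorname{cof}D^2v)\,d^3x=\beta\big(e[v]-v_{\nu\nu}\mathcal Lv\big)\,d^3x. \tag{6.6}$$
In polar coordinates,
$$\operatorname{div}_\xi B=w^{-2}(2\Phi\,\nu-\nabla_S\Phi),\qquad \operatorname{div}_\xi\operatorname{div}_\xi B=w^{-3}(2w\partial_w\Phi-\Delta_S\Phi)=m,$$
where the last equality is (6.1). Therefore the form $\alpha_0=\sum_j(\operatorname{div}_\xi B)_j*d\xi_j\in\mathcal S^\delta$ satisfies
$$d_\xi\Lambda_0=\omega\wedge\alpha_0,\qquad d_\xi\alpha_0=m\,d^3\xi. \tag{6.7}$$

*Step 3: the remainder.* By (6.5) and (6.7), the form $\alpha^{0,2}+\alpha_0\in\mathcal S^\delta$ is $d_\xi$-closed. So it equals $d_\xi\gamma$, where $\gamma=\mathcal I(\alpha^{0,2}+\alpha_0)\in\mathcal S^\delta$. Put
$$\Lambda_1=\Lambda-\Lambda_0+\omega\wedge\gamma\in\mathcal S^1 .$$
Then
$$d\Lambda_1=-\omega\wedge(\alpha-\alpha^{0,2})-d_x\Lambda_0+\omega\wedge d_x\gamma .$$
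This form belongs to $\mathcal S^1$, and each of its terms has at most two $\xi$-differentials. Hence $\mathcal I\,d\Lambda_1$ has at most one.

On $\Gamma$ we have $d\nu=w^{-1}(I-\nu\otimes\nu)D^2v\,dx$. The restriction of $\mathcal I\,d\Lambda_1$ to $\Gamma$ is therefore
$$\big(Z(x,\nabla v):D^2v+Z_0(x,\nabla v)\big)\,d^3x,$$
with $Z$ as in Lemma 6 and $Z_0\in\mathcal S^1$. Using $\omega|_\Gamma=0$, formula (6.3), Stokes' theorem and Lemma 6, we get
$$\Big|\int_\Gamma(\Lambda-\Lambda_0)\Big|=\Big|\int_\Gamma\mathcal I\,d\Lambda_1\Big|\le C\int_Q(1+|\nabla w|)\,dx .$$
Combine this with (6.4) and (6.6). ∎

## 7. Proof of Proposition 3

Lemmas 5 and 7 and the bounds (6.2) show that every admissible $v$ satisfies
$$\int_{B_1}w^{2s-2}e[v]\le C\int_Q\Big(1+|\nabla w|+w^{\delta-1}|D^2v|\,|\mathcal Lv|+w^{\delta-3}|\mathcal Lv|^3\Big). \tag{7.1}$$

Let $u\in C^\infty(\overline B_{11})$ solve $\mathcal Lu=0$, with $u(0)=0$ and $|\nabla u|\le\sigma/2$. By Sard's theorem, $v=u+\zeta\cdot x$ is admissible for almost every small $\zeta$. Since $a$ is smooth, $|\mathcal Lv|\le C'|\zeta|$, where $C'$ may depend on $u$, $\varepsilon$ and $\tau$.

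Average (7.1) over $|\zeta|<\eta$. For $0\le q<3$, the mean of $|\xi+\zeta|^{-q}$ over this ball is at most $C_q\eta^{-q}$, uniformly in $\xi$. So the last two terms contribute $O(\eta^\delta)$ for fixed $u$, $\varepsilon$ and $\tau$.

Now let $\eta\to0$. On the left, use Fatou's lemma. On the right, use dominated convergence, noting that $D^2u=0$ almost everywhere on $\{\nabla u=0\}$. With $w=|\nabla u|$ we obtain
$$\int_{B_1}w^{2s-2}e[u]\le C\int_Q(1+|\nabla w|). \tag{7.2}$$

Let $u$ now be as in Proposition 3. Apply (7.2) to $\frac\sigma{2r}\big(u(x_0+r\,\cdot)-u(x_0)\big)$ and use the Cauchy–Schwarz inequality. Whenever $B_{11r}(x_0)\subset B_2$,
$$\frac1r\int_{B_r(x_0)}w^{2s-2}e[u]\le C+C\Big(\frac1r\int_{B_{11r}(x_0)}|\nabla w|^2\Big)^{1/2}. \tag{7.3}$$

Define
$$E=\sup\Big\{\frac1r\int_{B_r(x)}|\nabla w|^2:\ B_{2r}(x)\subset B_2\Big\}.$$
This is finite because $u$ is smooth on $\overline B_2$. Cover any ball $B_r(x)$ in the supremum by a bounded number of balls $B_{r/22}(x_i)$ centred in it. Each $B_{r/2}(x_i)$ also occurs in the supremum. Thus (7.3) gives
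$$\frac1r\int_{B_r(x)}w^{2s-2}e[u]\le C+CE^{1/2}. \tag{7.4}$$
Since $w\le1$ and $s<1$, the integrand is at least $|\nabla w|^2$. Hence $E\le C+CE^{1/2}$, so $E\le C$. Inserting this in (7.4) proves the proposition. ∎

## 8. Proof of Theorem 1

By scaling, assume $r=1$, $u(0)=0$ and $|\nabla u|\le1$ in $B_2$. By scaling and covering, Proposition 3 holds for any pair of concentric balls and any gradient bound. It bounds $w^s$ in $W^{1,2}$, as one sees by approximating $w^s$ with $\max(w,\eta)^s$.

### The case $p<\infty$

Take $\tau=1/(p-2)$. Let $u_\varepsilon$ solve $\mathcal Lu_\varepsilon=0$, that is,
$$\operatorname{div}\big((\varepsilon/\tau+|\nabla u_\varepsilon|^2)^{(p-2)/2}\nabla u_\varepsilon\big)=0\quad\text{in }B_2,$$
with boundary values $u$. By the classical theory [D, L], the functions $u_\varepsilon$ are smooth in $B_2$ and converge to $u$ in $C^1_{\rm loc}(B_2)$. In particular $|\nabla u_\varepsilon|\le2$ on $B_{7/4}$ for small $\varepsilon$. Proposition 3 and weak lower semicontinuity give the main estimate.

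Moreover,
$$(\Delta u_\varepsilon)^2=(K-1)^2(u_\varepsilon)_{\nu\nu}^2\le(p-2)\,e[u_\varepsilon].$$
Proposition 3 with $s=1$ and the interior $W^{2,2}$ estimate for the Laplacian give (b).

### The case $p=\infty$

Take $\tau=0$. We use the following results of Evans and Smart [ES, Theorems 2.1 and 2.2] on the equation $\Delta_\infty v+\varepsilon\Delta v=0$. The constants are independent of small $\varepsilon$.

1. There are solutions $u_\varepsilon$, smooth in $B_2$ and with boundary values $u$, and they converge uniformly to $u$.
2. The gradient of a solution $v$ is bounded on each interior ball in terms of $\sup|v|$ and the distance to the boundary.
3. If a solution satisfies $|v-x_3|\le\eta$ on $B_2$ with $\eta$ small, then $|\nabla v|^2\le\partial_3v+C\sqrt\eta$ on $B_1$.

Let $u$ be differentiable at $x$, and rescale around $x$. Apply (3) if $\nabla u(x)\neq0$, and (2) if $\nabla u(x)=0$. In both cases
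$$\limsup_{\varepsilon\to0}|\nabla u_\varepsilon(x)|\le|\nabla u(x)| .$$
The gradients are locally bounded and converge weakly, so $\nabla u_\varepsilon\to\nabla u$ strongly in $L^2_{\rm loc}$. By (2) and Proposition 3, $|\nabla u_\varepsilon|^s$ is bounded in $W^{1,2}(B_1)$ by a constant depending only on $s$. Its limit is $|\nabla u|^s$, which proves the main estimate.

Finally, $K-1=w^2/\varepsilon$ when $\tau=0$. Hence
$$\int_{B_1}\big(\nabla|\nabla u_\varepsilon|\cdot\nabla u_\varepsilon\big)^2\le\varepsilon\int_{B_1}e[u_\varepsilon]\le C\varepsilon .$$
In the scalar product, the first factor converges weakly in $L^2$ and the second converges strongly. This proves (a). ∎

## 9. Proof of Theorem 2

Assume $w=|\nabla u|\le1$ in $B_4$. Let $\mathcal M$ be the Hardy–Littlewood maximal operator, and put
$$G=1+\Big(\mathcal M\big[\mathbf 1_{B_2}\big(|\nabla w|^2+p^{-1}|D^2u|^2\big)\big]\Big)^{1/2},$$
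omitting the Hessian term if $p=\infty$. By Theorem 1, $|B_1\cap\{G>t\}|\le Ct^{-2}$.

Write $d=|h|$. We claim that for almost every $x\in B_1$,
$$|u(x+h)+u(x-h)-2u(x)|\le C\,d^{4/3}\log(1/d)\,\min\{G(x),1/d\}^{1/3}. \tag{9.1}$$
Since $\int_{B_1}\min\{G,1/d\}^2\le C\log(1/d)$, this proves the estimate in the theorem. The $W^{t,6}$ bounds then follow from the characterisation of Besov spaces by second differences.

Let $x$ be a point of differentiability of $u$ and a Lebesgue point of $\nabla u$, and write $G=G(x)$. If $dG\ge1$, then (9.1) follows from the Lipschitz bound. Otherwise put $L=d^{2/3}G^{-1/3}$. Then
$$d\le L\le10^{-2},\qquad d\le LG\le1,\qquad d^2/L=L^2G=d^{4/3}G^{1/3}.$$

For finite $p$, the embedding $W^{2,2}\subset L^\infty$ and the Poincaré inequality on dyadic balls around $x$ give
$$|u(y)-u(x)-\nabla u(x)\cdot(y-x)|\le C\sqrt p\,G\,|y-x|^2\qquad(|y-x|\le1). \tag{9.2}$$
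If $p\le5/(LG)$, the left side of (9.1) is therefore at most $Cd^{5/3}G^{2/3}\le Cd^{4/3}G^{1/3}$. So assume from now on that $5/(LG)<p\le\infty$.

*Step 1: a steep chord.* Let
$$S(r)=\frac1r\Big(u(x)-\min_{\partial B_r(x)}u\Big)\in[0,1].$$
Compare $u$ with multiples of $|y-x|^{1-2/(p-1)}$ in punctured balls, or with cones when $p=\infty$ [CEG]. This shows that $r^{2/(p-1)}S(r)$ is nondecreasing.

For $p=\infty$ we get $S(L)\ge w(x)$. For finite $p$, (9.2) gives $S(L/\sqrt p)\ge w(x)-CLG$, and
$$S(L)\ge p^{-1/(p-1)}S(L/\sqrt p)\ge S(L/\sqrt p)-\frac{\log p}{p-1}.$$
The last fraction is at most $CLG\log(1/d)$, because $p>5/(LG)$ and $LG\ge d$. In both cases there is thus a point $y$ with $|y-x|=L$ and
$$u(x)-u(y)\ge L\,w(x)-CL^2G\log(1/d). \tag{9.3}$$

*Step 2: an upper bound on all chords.* Let $z\in\overline B_L(x)$. Let $u_r$ and $w_r$ denote averages over balls of radius $r$. Then $|u-u_r|\le r$ and $|\nabla u_r|\le w_r$.

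For $r\le L$, let $V_r$ be the $r$-neighbourhood of the segment $[y,z]$. By the Cauchy–Schwarz inequality,
$$\int_{[y,z]}|\partial_rw_r|\le\frac C{r^2}\int_{V_r}|\nabla w|\le\frac C{r^2}(Lr^2)^{1/2}(L^3G^2)^{1/2}=\frac{CL^2G}r .$$
The Poincaré inequality gives $|w_L-w(x)|\le CLG$ on $\overline B_L(x)$. Integrating in $r$ from $d^2$ to $L$, we obtain
$$u(z)-u(y)\le2d^2+\int_{[y,z]}w_{d^2}\le w(x)|z-y|+CL^2G\log(1/d). \tag{9.4}$$

*Step 3: conclusion.* Add (9.4) for $z=x+h$ and $z=x-h$, and subtract twice (9.3). Since
$$|x+h-y|+|x-h-y|\le2\sqrt{L^2+d^2}\le2L+d^2/L,$$
we get
$$u(x+h)+u(x-h)-2u(x)\le d^2/L+CL^2G\log(1/d).$$
The same argument applies to $-u$. This proves (9.1). ∎
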